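# Square-root regret for oracle-efficient adversarial contextual bandits without a context sampler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study contextual bandits with $K$ actions and $N$ policies, where the policy class is accessed through an offline optimization oracle. Contexts are i.i.d. from an unknown distribution, and an adaptive adversary chooses the costs. We give a polynomial-time algorithm with regret $O(\sqrt{KT\log(NT/\delta)}\,\log^3T)$ with probability $1-\delta$, which is optimal up to logarithmic factors. The best previous dependence on $T$ in this model was $\widetilde O(T^{2/3})$. A square-root rate was known only for a learner that can draw extra contexts and faces cost functions fixed in advance. Our algorithm stabilizes empirical risk minimization with synthetic data from a Pólya urn, and uses a new reduction from bandit feedback to full information.

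## 1. The problem and the result

Let $\Pi$ be a class of at most $N$ policies $\pi:\mathcal X\to[K]$. Each of $T$ rounds proceeds as follows.

1. A context $x_t\sim\mathcal D$ is drawn independently of the past. The learner sees it and forms a distribution $p_t$ on $[K]$.
2. The adversary chooses $c_t\in[0,1]^K$. It knows $x_t$, $p_t$ and everything from earlier rounds, including the learner's coins.
3. The learner plays $a_t\sim p_t$ and sees only $c_t(a_t)$.

The regret is
$$\mathrm{Reg}_T=\sum_t c_t(a_t)-\min_{\pi\in\Pi}\sum_t c_t(\pi(x_t)).$$

The learner does not know $\mathcal D$ and cannot sample from it. It accesses $\Pi$ through an **ERM oracle**: given a list $(x_i,a_i,w_i)$ with $w_i\in\mathbb Z$, the oracle returns a minimizer of $\sum_i w_i\mathbf 1\{\pi(x_i)=a_i\}$. Ties are broken by an arbitrary fixed rule. All maps are assumed measurable.

### Previous results

Exp4 [5] has regret $O(\sqrt{KT\log N})$, but it enumerates $\Pi$. This rate is optimal up to logarithmic factors even for i.i.d. data [2]. With an oracle, it is nearly attainable when the costs are also i.i.d. [3, 11]. When contexts and costs are both adversarial, efficient learning with an oracle is impossible in general [12].

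For i.i.d. contexts and adversarial costs, the known oracle-efficient bounds on expected regret are as follows.

| Reference | Sampler for $\mathcal D$ | Regret |
|---|---|---|
| Rakhlin and Sridharan, 2016 [17] | needed | $O(K^{1/2}T^{3/4}(\log N)^{1/4})$ |
| Syrgkanis et al., 2016 [19] | needed | $O((KT)^{2/3}(\log N)^{1/3})$ |
| Banihashem et al., 2023 [7] | needed | $O(T^{2/3}(K\log N)^{1/3})$ |
| Banihashem and Hajiaghayi, 2026 [6], for cost functions fixed before play | needed | $O(\sqrt{KT\log N}\,\log(KT))$ |
| Wu, Sima and Szpankowski, 2024 [21] | not needed | $\widetilde O((K^{2/3}(\log N)^{1/3}+K)T^{4/5})$ |
| Buzaglo and Hazan, 2026 [8] | not needed | $O((KT)^{2/3}(\log N)^{1/3}\log^{4/3}T)$ |

Banihashem et al. [7] asked whether the optimal rate is attainable, and whether the sampler can be removed. The table shows that these questions have so far been answered only separately.

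With *full* feedback and no sampler, Buzaglo and Hazan [8] obtained the square-root rate, answering a question of Lazaric and Munos [14]. See also [20] for smoothed contexts. The passage to bandits in [8] uses uniform exploration, which gives $T^{2/3}$.

### What is new

**Theorem 1.** Let $K,T\ge2$ and $\delta\in(0,1)$. Given $K,T,N,\delta$, the algorithm of Section 3 guarantees, for every $\mathcal D$ and every adaptive adversary,
$$\mathrm{Reg}_T\le C\sqrt{KT\log(NT/\delta)}\;\log^3T$$
with probability at least $1-\delta$. Here $C$ is a universal constant.

The algorithm uses only the observed contexts. Each round takes $O(KT)$ oracle calls, on lists of length at most $T$, and $O(KT^2)$ other operations. A policy evaluation or an elementary random draw counts as one operation.

Taking $\delta=1/T$ gives expected regret $\widetilde O(\sqrt{KT\log N})$. Compared with [8], the exponent of both $T$ and $K$ falls from $2/3$ to the optimal $1/2$. Compared with [6], we remove the sampler, allow adaptive adversaries and obtain a high-probability bound, at the price of extra logarithmic factors. Section 5 extends the theorem to value-only oracles and to infinite classes.

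### Ideas and credit

Our starting point is the work of Menicucci, Beraha, Favaro and Lazzarini [15] on private synthetic data. They sample from the posterior predictive of a Dirichlet process, which is a Pólya urn. Changing one record multiplies the likelihood of the synthetic sample by an explicit function of the synthetic counts, and they deduce differential privacy.

We use the same likelihood ratio to express the influence of a record on ERM as a covariance (Lemma 2). The general link between privacy and online stability is developed in [1]. As in [15], the ratio gives no control at a value absent from the data. For such points we adapt the holdout argument of [8] (Lemma 3). The result is a full-information learner whose regret against a hypothesis scales with that hypothesis's mass (Proposition 4).

The main new step is the reduction. The full-information analysis needs i.i.d. points with weights of one size. Efficient exploration produces adaptively chosen weights of many sizes. We therefore split each cost between a *master*, which chooses the actions and never sees a cost, and an *auditor*. Each auditor works at one sampling rate, on a region fixed before it starts, so its points are i.i.d.

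We also use three familiar devices: bonuses that offset estimation variance [4, 5], a bias that cancels second-order terms [9], and dyadic restarts [10].

### A martingale inequality

Let $(X_t)$ be adapted to a filtration, and let $\mathbb E_t$ denote conditional expectation given the steps before $t$. If $\eta>0$ is a constant with $\eta|X_t|\le1$, then with probability at least $1-e^{-\lambda}$,
$$\sum_tX_t\le\sum_t\big(\mathbb E_tX_t+\eta\,\mathbb E_tX_t^2\big)+\lambda/\eta.\tag{1}$$
Indeed, $e^u\le1+u+u^2$ for $|u|\le 1$, so $\exp\sum_t(\eta X_t-\eta\mathbb E_tX_t-\eta^2\mathbb E_tX_t^2)$ has mean at most $1$. Markov's inequality gives (1).

## 2. Learning from Pólya-urn data

Let $P$ be a distribution on a space $\mathcal Z$, and write $Pg=\int g\,dP$. Let $\mathcal H$ be a class of at most $N$ functions $\mathcal Z\to\{0,1\}$. The loss of $h$ on a record $(z,y)$ is $y\,h(z)$.

### 2.1 The mechanism

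Suppose we have records $(z_i,Y_i)_{i\le n}$ with $Y_i\in\{\pm1\}$. Put one copy of each of the $2n$ records $(z_i,+1)$ and $(z_i,-1)$ in an urn. Repeatedly draw a record and return it with a duplicate. This is the Dirichlet-process mechanism of [15] with strength parameter tending to zero, that is, the predictive of the Bayesian bootstrap [18].

Stop after $q$ draws, where $q$ has probability $\binom{q+2n-1}{q}2^{-q-2n}$. Given $q$, the count vector is uniform over its $\binom{q+2n-1}{q}$ possible values. Hence the synthetic counts $G_i^+,G_i^-$ are independent and geometric, with $\Pr(G=k)=2^{-k-1}$ for $k\ge0$. They can be sampled directly.

Seeding the urn with a second copy of a record adds an independent geometric variable $G'$ to its count. The likelihood ratio is
$$\frac{\Pr(G+G'=k)}{\Pr(G=k)}=\frac{1+k}{2}.\tag{2}$$
This is the random-sample-size form of the ratio in [15, proof of Corollary 1].

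Now run ERM on the real and synthetic records together. Put
$$\xi_i=G_i^+-G_i^-,\qquad S(h)=\sum_{i\le n}(Y_i+\xi_i)h(z_i),\qquad \hat h\in\arg\min_{h\in\mathcal H}S(h).$$
Ties are broken by a fixed function of the points and the weights $Y_i+\xi_i$. Define the **margin**
$$m(z)=\min\{S(h)-S(\hat h):h(z)\ne\hat h(z)\}\in\{0,1,2,\dots\}\cup\{\infty\}.$$
We measure instability at $z$ by $2^{-m(z)}$. The symbol $\mathbb E_\xi$ averages over the synthetic counts, with the real records fixed.

**Lemma 2.** For all real records and every $i\le n$,
$$\mathbb E_\xi\,2^{-m(z_i)}\le-\mathbb E_\xi\big[\xi_i\,\hat h(z_i)\big].$$

*Proof.* If all hypotheses agree at $z_i$, both sides vanish. Otherwise, let $\hat h^{\pm}$ be the output after adding $G'$ to $G_i^{\pm}$, using the same $G'$ for both signs. By (2),
$$\mathbb E\big[\hat h^-(z_i)-\hat h^+(z_i)\big]=\mathbb E_\xi\Big[\frac{(1+G_i^-)-(1+G_i^+)}2\,\hat h(z_i)\Big]=-\tfrac12\mathbb E_\xi\big[\xi_i\hat h(z_i)\big].$$

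Let $D=\min_{h(z_i)=1}S(h)-\min_{h(z_i)=0}S(h)$, so that $|D|=m(z_i)$. The output at $z_i$ is $1$ when this gap is negative and $0$ when it is positive. The two modifications change the gap to $D-G'$ and $D+G'$.

If $G'=0$, the two outputs coincide. If $G'\ge1$, then $D-G'<0$ or $D+G'>0$, so $\hat h^-(z_i)\ge\hat h^+(z_i)$. If $G'>|D|$, the difference is $1$. The left side of the display is therefore at least $\Pr(G'>m(z_i))=\frac12\mathbb E_\xi2^{-m(z_i)}$. ∎

### 2.2 Stability at a fresh point

The next proof uses the idea of [8] that strongly perturbed points act as a holdout set. We replace their Gaussian change of measure by a count of sign patterns. We also keep the factor $P\hat h$, which the reduction needs.

**Lemma 3.** Let $z_1,\dots,z_n$ be i.i.d. from $P$, with $n\ge1$. Let $\ell\ge\log(2en)$, $0<\alpha\le1/3$ and $\lambda\ge1$. With probability at least $1-6Ne^{-\lambda}$, simultaneously for all $Y\in\{\pm1\}^n$,
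$$\mathbb E_\xi\,P2^{-m}\le15\ell\alpha\,\mathbb E_\xi P\hat h+\frac{7\ell\lambda}{\alpha n}.\tag{3}$$

*Proof.* **Step 1: statistics that do not involve the labels.** For $\alpha\le1/3$,
$$\mathbb Ee^{-\alpha\xi_i}=(5-4\cosh\alpha)^{-1}\le1+3\alpha^2.$$
Thus $\mathbb Ee^{-\alpha\xi_ih(z_i)}\le e^{3\alpha^2Ph}$, and
$$\Lambda_1=\sum_h\exp\Big(-\alpha\sum_i\xi_ih(z_i)-3\alpha^2nPh\Big)$$
has mean at most $N$.

For fixed $h$, put $\xi_i^h=(1-2h(z_i))\xi_i$ and $F_h=\{i:\xi_i^h\le-1\}$. By symmetry, the vector $\xi^h$ has the law of $\xi$ and is independent of the points. Since $\Pr(\xi_i\le-1)=1/3$ and $(1-e^{-1})/3\ge1/5$, the statistic
$$\Lambda_2=\sum_h\exp(n/5-|F_h|)$$
has mean at most $N$.

Next fix an integer $k\ge0$, a hypothesis $h$, a set $I\subseteq[n]$ and signs $v\in\{\pm1\}^I$. Let $\mathcal C$ consist of those $h'\in\mathcal H$ for which
$$h'(z_i)=h(z_i)\ \text{ for all } i\notin F_h\cup I,\qquad \sum_{i\in I}(\xi_i^h+v_i)\mathbf 1\{h'(z_i)\ne h(z_i)\}\le k.$$
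Let $W=W(k,h,I,v)$ be the set of points at which some member of $\mathcal C$ differs from $h$.

The set $W$ is determined by $\xi^h$ and by the points with indices outside $F_h\setminus I$. Given these, the remaining points are i.i.d. from $P$. They all miss $W$ with probability at most $e^{-|F_h\setminus I|P(W)}$. Consequently
$$\Lambda_{3,k}=\sum_{h,I,v}(2n)^{-|I|}\,e^{|F_h\setminus I|P(W)}\,\mathbf 1\{z_i\notin W\text{ for all }i\in F_h\setminus I\}$$
has mean at most $N\sum_In^{-|I|}=N(1+1/n)^n\le eN$.

Set $\Lambda=1+\Lambda_1+\Lambda_2+\sum_{k\ge0}2^{-k-1}\Lambda_{3,k}$, so $\mathbb E\Lambda\le6N$. By Markov's and Jensen's inequalities, with probability at least $1-6Ne^{-\lambda}$ over the points,
$$\mathbb E_\xi\log\Lambda\le\log\mathbb E_\xi\Lambda\le\lambda.$$
Fix such points and any labels $Y$.

**Step 2: the observed points.** The term $h=\hat h$ of $\Lambda_1$ gives
$$-\sum_i\xi_i\hat h(z_i)\le3\alpha nP\hat h+\alpha^{-1}\log\Lambda.$$
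By Lemma 2,
$$\mathbb E_\xi\sum_i2^{-m(z_i)}\le3\alpha n\,\mathbb E_\xi P\hat h+\lambda/\alpha.\tag{4}$$

**Step 3: a fresh point.** Let $U_k=\{z:m(z)\le k\}$ and $I_k=\{i:z_i\in U_k\}$. Put $v_i=(1-2\hat h(z_i))Y_i$. For every $h'$,
$$S(h')-S(\hat h)=\sum_i(\xi_i^{\hat h}+v_i)\mathbf 1\{h'(z_i)\ne\hat h(z_i)\}.$$
The coefficients with $i\in F_{\hat h}$ are nonpositive.

Consider $\mathcal C$ for the tuple $(k,\hat h,I_k,v|_{I_k})$. By the display, every member satisfies $S(h')-S(\hat h)\le k$. Conversely, every $h'$ satisfying this inequality agrees with $\hat h$ at all $z_i$ with $i\notin I_k$, and so belongs to $\mathcal C$. Hence $W=U_k$, and the indicator in the corresponding term of $\Lambda_{3,k}$ equals $1$. It follows that
$$|F_{\hat h}\setminus I_k|\,P(U_k)\le|I_k|\log(2n)+\log\Lambda_{3,k}.$$

The statistic $\Lambda_2$ gives $n/5\le|F_{\hat h}\setminus I_k|+|I_k|+\log\Lambda$. Since $\log\Lambda\ge0$ and $P(U_k)\le1$,
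$$\tfrac n5P(U_k)\le\ell|I_k|+\log\Lambda_{3,k}+\log\Lambda.$$

Multiply by $2^{-k-1}$ and sum over $k\ge0$. Using $2^{-m}=\sum_k2^{-k-1}\mathbf 1\{m\le k\}$ and concavity of the logarithm, we obtain
$$\tfrac n5P2^{-m}\le\ell\sum_i2^{-m(z_i)}+2\log\Lambda.$$
Take $\mathbb E_\xi$ and apply (4). This gives (3), because $10\le2\ell/\alpha$. ∎

### 2.3 The online learner

For $0<\varepsilon\le1$, the learner $\mathrm{Urn}(\mathcal H,n,\varepsilon)$ runs for steps $t=1,\dots,n$. Put $\varepsilon_t=\min\{1,\varepsilon\sqrt{n/t}\}$.

- A **draw** at step $t$ is the output $\hat h_t$ of the mechanism on $(z_i,Y_i)_{i<t}$, using fresh synthetic counts. It costs one oracle call.
- On receiving $z_t$ and a label $y_t\in[-1,1]$, the learner uses a fresh coin to choose $Y_t\in\{\pm1\}$ with mean $(y_t+\varepsilon_t)/2$. It stores $(z_t,Y_t)$.

Let $\bar h_t(z)=\mathbb E_\xi\hat h_t(z)$, and define the conditional regret
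$$\psi_t(h)=\mathbb E_t\big[y_t(\bar h_t(z_t)-h(z_t))\big].$$

**Proposition 4.** Suppose each $z_t\sim P$ is independent of the earlier steps. The label $y_t$ may depend on $z_t$, on the past and on the current draws. Let $\ell\ge\log(2en)$ and $\lambda\ge1$. With probability at least $1-6nNe^{-\lambda}$, every $h\in\mathcal H$ satisfies
$$\sum_{t=1}^n\psi_t(h)\le3\varepsilon n\,Ph+C_0\,\ell^2\lambda\,(\ell+1/\varepsilon),$$
where $C_0=15000$.

*Proof.* Let $m_t$ be the margin at step $t$, and put $\phi_t(z)=\mathbb E_\xi2^{-m_t(z)}$. We first telescope, as in the analysis of follow-the-perturbed-leader [13].

Fix the whole sequence of stored records. Attach to it one independent sequence of synthetic counts, used only in this calculation. Put $w_t=Y_t+\xi_t$ and $V_t=\min_h\sum_{i\le t}w_ih(z_i)$. Treating separately the hypotheses that agree and disagree with $\hat h_t$ at $z_t$ gives
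$$V_t\ge V_{t-1}+w_t\hat h_t(z_t)-\big((2\hat h_t(z_t)-1)w_t-m_t(z_t)\big)_+.$$
Here $\pm w_t\le1+G_t^{\pm}$, and the counts $G_t^\pm$ are independent of $(\hat h_t,m_t)$. For integers $m\ge0$ we have $\mathbb E(1+G-m)_+=2^{1-m}$. Therefore, for every $h$,
$$\sum_tY_th(z_t)\ge\mathbb E_\xi V_n\ge\sum_tY_t\bar h_t(z_t)-2\sum_t\phi_t(z_t).$$
In other words, $\sum_tX_t\ge0$ always, where
$$X_t=2Y_t\big(h(z_t)-\bar h_t(z_t)\big)+4\phi_t(z_t).$$

We have $|X_t|\le6$, and
$$\mathbb E_tX_t=-\psi_t(h)+\varepsilon_t(Ph-P\bar h_t)+4P\phi_t,\qquad \mathbb E_tX_t^2\le8(Ph+P\bar h_t)+32P\phi_t.$$
Apply (1) with $\eta=\varepsilon/32$ and use $\varepsilon\le\varepsilon_t$. Except with probability $Ne^{-\lambda}$, every $h$ satisfies
$$\sum_t\psi_t(h)\le\sum_t\Big(\tfrac54\varepsilon_tPh-\tfrac34\varepsilon_tP\bar h_t+5P\phi_t\Big)+\frac{32\lambda}\varepsilon.\tag{5}$$

For each $t\ge2$, apply Lemma 3 to the first $t-1$ points, with $\alpha=\varepsilon_t/(100\ell)$. The lemma is uniform in the labels, so adaptivity causes no difficulty. Except with total probability $6(n-1)Ne^{-\lambda}$,
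$$5P\phi_t\le\tfrac34\varepsilon_tP\bar h_t+\frac{7000\,\ell^2\lambda}{\varepsilon_t\,t}.$$
This inequality is trivial for $t=1$. Substitute it into (5), and use $\sum_t\varepsilon_t\le2\varepsilon n$ and $\sum_t1/(\varepsilon_tt)\le\ell+2/\varepsilon$. ∎

## 3. The bandit algorithm

We may assume that $T$ is a power of two, by appending rounds with zero costs. Number the rounds $0,\dots,T-1$. Set
$$L=\log_2(4T),\qquad\lambda=\log(13L^2TN/\delta),\qquad\omega=\sqrt{KT\lambda}.$$
Let $\rho$ be the power of two in $[L\omega,2L\omega)$, and put
$$R=6L\rho,\qquad M=\lceil KT/\lambda\rceil.$$
If $\rho>T$, Theorem 1 follows from $\mathrm{Reg}_T\le T$. So assume $\rho\le T$, which implies $\lambda\le T$.

Every learner below receives points $z_t=(x_t,u_t,\zeta_t)$. Here $u_t$ is uniform on $[K]$ and $\zeta_t$ is uniform on $[0,1]$, both drawn with fresh coins. These points are i.i.d.

### The master

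The master is $\mathrm{Urn}(\mathcal H^*,T,\rho/T)$, where $\mathcal H^*$ consists of the functions
$$h^*_\pi(x,u,\zeta)=\mathbf 1\{\pi(x)=u\},\qquad\pi\in\Pi.$$
A draw is one call to the oracle for $\Pi$ and returns a policy. At the start of round $t$, we take $M$ independent draws and store them. Let $f_t(x,a)$ be the fraction of them that choose $a$ at $x$.

### Levels and bonuses

Every pair $(x,a)$ has a level $j_t$, an exploration rate $r_t$ and a bonus $\beta_t$. Suppressing the pair from the notation, set $j_0=0$ and
$$r_t=\frac{2^{-j_t}}K,\qquad\beta_t=\mathbf 1\{f_t<r_t\},\qquad B_t=\sum_{t'<t}\beta_{t'},$$
$$j_{t+1}=\begin{cases}j_t+1&\text{if }B_{t+1}\ge R\,2^{j_t+1}\text{ and }\rho\,2^{j_t+1}\text{ divides }t+1,\\ j_t&\text{otherwise.}\end{cases}$$
These quantities are defined for all contexts, observed or not. When $x_t$ arrives, we compute its history by evaluating the stored policies on it. The function $j_t$ is determined before round $t$.

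Let $\tau_j(x,a)\le T-1$ be the first round at level $j$, if there is one. A *dyadic interval* is a set of rounds $[i2^k,(i+1)2^k)\subseteq[0,T)$. Let $\mathcal J_j(x,a)$ be the family of maximal dyadic intervals contained in $[\tau_j,T)$. It partitions $[\tau_j,T)$. If level $j$ is never reached, the family is empty.

**Lemma 5.** For every pair $(x,a)$:

- (a) $R\,2^{j_{T-1}}\le R+B_T$.
- (b) Each $\mathcal J_j$ has at most $L$ members, all of length at least $\rho2^j$. At most $L$ levels occur.
- (c) $\sum_t\beta_tr_t\le4RL/K$.

*Proof.* (a) Reaching a level $j\ge1$ requires at least $R2^j$ bonuses.

(b) A maximal interval other than $[0,T)$ is a right child whose left sibling is not contained in $[\tau_j,T)$. It is therefore the first dyadic interval of its length in $[\tau_j,T)$. So the lengths are distinct, and there are at most $L$ of them.

For $j=0$ the only interval is $[0,T)$. For $j\ge1$, the round $\tau_j<T$ is a positive multiple of $\rho2^j$. Hence $[\tau_j,T)$ is a union of dyadic intervals of length $\rho2^j$. In particular, $j\le\log_2T$.

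(c) Once the pair has collected $R2^{j+1}$ bonuses at level $j$, it stays there for at most $\rho2^{j+1}$ more rounds. It thus collects at most $R2^{j+2}$ bonuses at that level, each contributing $2^{-j}/K$. Sum over the levels. ∎

### The auditors

There is one auditor for each $j\ge0$ and each dyadic interval $J$ with $|J|\ge\rho2^j$. Its region is
$$A_{j,J}=\{(x,a):J\in\mathcal J_j(x,a)\}.$$
**This region is determined before $J$ begins.** Indeed, membership depends only on $\tau_j$ and requires $\tau_j\le\min J$.

During $J$, the auditor runs $\mathrm{Urn}(\mathcal H^{j,J},|J|,\rho2^j/|J|)$ on the class of functions
$$h^{j,J}_\pi(x,u,\zeta)=\mathbf 1\{\pi(x)=u\}\,\mathbf 1\{(x,u)\in A_{j,J}\}\,\mathbf 1\{\zeta\le2^{-j}\}.$$
A draw is again one call to the oracle for $\Pi$, on the records where the last two indicators equal $1$.

The auditor **responsible** for $(x,a)$ in round $t$ has $j=j_t(x,a)$ and $t\in J\in\mathcal J_j(x,a)$. It is unique, it exists by Lemma 5(b), and its region contains $(x,a)$.

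### Round $t$

1. Form $f_t$ and observe $x_t$. Write $f(a)$, $r(a)$ and $\beta(a)$ for the current values at $(x_t,a)$.
2. For each $a$, take $M$ draws from the auditor responsible for $(x_t,a)$. Let $g(a)$ be the fraction that choose $a$ at $x_t$. Set $s(a)=\mathbf 1\{f(a)>g(a)\}$.
3. Draw $(u_t,\zeta_t)$. If $\zeta_t\le Kr(u_t)$, call the round a **probe** and play $a_t=u_t$. Otherwise play $a$ with probability proportional to $(f(a)-r(a))_+$.
4. Give the master the point $z_t$ with label $s(u_t)-\beta(u_t)$.
5. Give $z_t$ to every running auditor. On a probe, the auditor responsible for $(x_t,u_t)$ gets the label $c_t(u_t)-s(u_t)$. In every other case the label is $0$.

The adversary fixes $c_t$ before the coins of step 3 are drawn. All labels lie in $[-1,1]$, and the only cost used is the observed one.

A probe of $a$ has probability $r(a)$. The remaining probability is $1-\sum_ar(a)$, which is at most $\sum_a(f(a)-r(a))_+$. So step 3 is well defined, and
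$$p_t(a)\le r(a)+(f(a)-r(a))_+\le f(a)+\beta(a)r(a).\tag{6}$$

**Resources.** Only $s(u_t)$ is used, so step 2 can be postponed and carried out for $a=u_t$ alone. A round then takes $2M=O(KT)$ oracle calls. Generating the weights and computing the history of $x_t$ take $O(TM+TK)=O(KT^2)$ operations. At most $L^2$ auditors run at any time.

## 4. Proof of Theorem 1

### Step 1: splitting the costs

Fix $\pi$ and a round $t$. Write $c=c_t$ and $\chi(a)=\mathbf 1\{\pi(x_t)=a\}$. Since $0\le c(a)\le1$, the definition of $s$ gives $(c(a)-s(a))(f(a)-g(a))\le0$. Equivalently,
$$c(a)f(a)\le s(a)f(a)+(c(a)-s(a))g(a).$$
Combine this with (6) and with $\beta f\le\beta r$. Suppressing the argument $a$,
$$\sum_ap_tc\le\sum_a\big[(s-\beta)f+(c-s)g+2\beta r\big].$$
The two coefficients $s-\beta$ and $c-s$ add up to $c-\beta$. Hence
$$\sum_a\big[p_tc-c\chi+\beta\chi-2\beta r\big]\le\sum_a(s-\beta)(f-\chi)+\sum_a(c-s)(g-\chi).\tag{7}$$

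Define
$$X_t^\pi=c_t(a_t)-c_t(\pi(x_t))+\int\Big[\beta_t(x,\pi(x))-2\sum_a\beta_t(x,a)r_t(x,a)\Big]\mathcal D(dx).$$
Then $|X_t^\pi|\le3$. Let $\mathbb E_t$ condition on all earlier rounds. The context $x_t$ is independent of these rounds and of the function $f_t$. So the left side of (7) has conditional mean $\mathbb E_tX_t^\pi$.

Let $\bar f(a)$ and $\bar g(a)$ be the means of $f(a)$ and $g(a)$ given the past and $x_t$. Under this conditioning, each of $f(a)$ and $g(a)$ is an average of $M$ independent Bernoulli variables. Its mean absolute deviation is at most $1/(2\sqrt M)$. The coefficients in (7) have absolute value at most $1$. Replacing $f,g$ by $\bar f,\bar g$, with the coefficients unchanged, therefore changes the mean of the right side by at most $K/\sqrt M$.

The pair $(u_t,\zeta_t)$ is independent of everything appearing in (7). Write $\psi_t^*(\pi)$ and $\psi_t^{j,J}(\pi)$ for the conditional regrets of the master and the auditors against $\pi$. Averaging over $u_t$ gives
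$$\mathbb E_t\sum_a(s-\beta)(\bar f-\chi)=K\psi^*_t(\pi).$$
An action whose responsible auditor is $(j,J)$ is probed with probability $1/(K2^j)$. On that event, the auditor's mean prediction is $\bar g(a)$ and $h_\pi^{j,J}(z_t)=\chi(a)$. Thus
$$\mathbb E_t\sum_a(c-s)(\bar g-\chi)=\sum_{(j,J):\,t\in J}K2^j\,\psi_t^{j,J}(\pi).$$

Sum over $t$ and use $TK/\sqrt M\le\omega$:
$$\sum_t\mathbb E_tX_t^\pi\le\omega+K\sum_t\psi_t^*(\pi)+\sum_{j,J}K2^j\sum_{t\in J}\psi_t^{j,J}(\pi).\tag{8}$$

### Step 2: summing the learners' guarantees

Apply Proposition 4 to every learner, with $\ell=L\ge\log(2eT)$. For an auditor, apply it conditionally on the rounds before $J$. Its class is then fixed and its points are i.i.d.

The learners' lengths add up to at most $T+L^2T\le2L^2T$. All the guarantees therefore hold, for all $\pi$, except with probability $12L^2TNe^{-\lambda}$. Assume that they do.

Since $Ph_\pi^*=1/K$ and $\rho\le T$, the master contributes at most
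$$3\rho+C_0L^2\lambda K(L+T/\rho)\le3\rho+2C_0L^3\omega^2/\rho\tag{9}$$
to (8).

Let $\mu_\pi(A)=\mathcal D\{x:(x,\pi(x))\in A\}$. Then $Ph_\pi^{j,J}=\mu_\pi(A_{j,J})/(K2^j)$. So auditor $(j,J)$ contributes at most
$$3\rho\,2^j\mu_\pi(A_{j,J})+C_0L^2\lambda K\big(2^jL+|J|/\rho\big).\tag{10}$$

For fixed $j$, there are at most $2T/(\rho2^j)$ intervals, of total length at most $LT$. There are at most $L$ values of $j$. The second terms in (10) thus sum to at most $3C_0L^4\omega^2/\rho$.

For the first terms, let
$$b(\pi)=\int B_T(x,\pi(x))\,\mathcal D(dx)$$
be the total bonus of $\pi$. By Lemma 5(b), a pair lies in at most $L$ regions of each level that it reaches, and in none of any other level. Using Lemma 5(a) and $R=6L\rho$,
$$\sum_{j,J}3\rho\,2^j\mu_\pi(A_{j,J})\le6L\rho\int2^{j_{T-1}(x,\pi(x))}\,\mathcal D(dx)\le R+b(\pi).$$
Together with (8) and (9), this gives
$$\sum_t\mathbb E_tX_t^\pi\le b(\pi)+\omega+3\rho+R+5C_0L^4\omega^2/\rho.\tag{11}$$

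### Step 3: the bonus cancels

Apply (1) to $(X_t^\pi)$ with $\eta=\frac13\sqrt{\lambda/T}$. Except with probability $Ne^{-\lambda}$, every $\pi$ satisfies
$$\sum_tX_t^\pi\le\sum_t\mathbb E_tX_t^\pi+6\omega.\tag{12}$$
By the definition of $X_t^\pi$ and Lemma 5(c),
$$\sum_t\big[c_t(a_t)-c_t(\pi(x_t))\big]\le\sum_tX_t^\pi-b(\pi)+8RL.\tag{13}$$

Combining (11)–(13), the term $b(\pi)$ cancels:
$$\mathrm{Reg}_T\le7\omega+3\rho+9RL+5C_0L^4\omega^2/\rho=O(L^3\omega).$$
The last step uses $L\omega\le\rho<2L\omega$ and $R=6L\rho$. The total failure probability is at most $13L^2TNe^{-\lambda}=\delta$. Since $L=O(\log T)$ and $\lambda=O(\log(NT/\delta))$, the theorem follows. ∎

## 5. Two extensions

The bandit algorithms of [6, 7, 8] use an oracle that returns only the optimal value. This weaker oracle also suffices here.

**Corollary 6.** The regret bound of Theorem 1 holds with a value oracle, using polynomial time and $O(K^2T^2)$ calls per round.

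*Proof.* Represent a draw by its weighted list. Define its action at $x$ to be the least $a$ chosen at $x$ by some minimizer. An action qualifies exactly when appending $(x,a,-1)$ lowers the optimal value by $1$. One evaluation therefore takes $K+1$ calls, and a round needs $O(TM)$ evaluations.

At each point $z$, the induced prediction agrees with some minimizer of $S$. It can differ from $\hat h_t(z)$ only if $m_t(z)=0$. The mean prediction thus changes by at most $\phi_t(z)$, and $\psi_t(h)$ increases by at most $P\phi_t$.

This replaces $5P\phi_t$ by $6P\phi_t$ in (5). Taking $\alpha=\varepsilon_t/(120\ell)$ proves Proposition 4 with $C_0=21000$. Sections 3 and 4 do not otherwise use that a draw belongs to $\Pi$. ∎

**Corollary 7.** Let $\Pi$ be a possibly infinite class of Natarajan dimension $d\ge1$. With the same resources, the algorithm achieves, with probability at least $1-\delta$,
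$$\mathrm{Reg}_T=O\Big(\sqrt{KTd\log(KT/\delta)}\;\log^3T\Big).$$

*Proof.* Let $n_0=\lceil T^2/\delta\rceil$. By Natarajan's lemma [16], $\Pi$ has at most $N=(n_0K^2)^d$ restrictions to any $n_0$ points. Run the algorithm with this $N$ and failure probability $\delta/2$.

For the analysis, draw a pool of $n_0$ i.i.d. contexts, and generate $x_0,\dots,x_{T-1}$ from it uniformly with replacement. The algorithm evaluates policies only on observed contexts. Conditionally on the pool, Theorem 1 therefore applies to the restricted class.

Some pool index repeats with probability at most $T^2/(2n_0)\le\delta/2$. Conditionally on no repetition, the contexts are i.i.d. from $\mathcal D$. The pooled game and the real game can thus be coupled to agree with probability at least $1-\delta/2$. ∎

**What remains.** We have not optimized the logarithmic factors. We also make $O(KT)$ oracle calls per round, whereas the $T^{2/3}$ algorithms of [7, 8] make $O(K)$. The proof needs i.i.d. contexts and does not cover the transductive model of [19].

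## References

1. J. Abernethy, Y. H. Jung, C. Lee, A. McMillan, A. Tewari. Online learning via the differential privacy lens. NeurIPS, 2019.
2. A. Agarwal, M. Dudík, S. Kale, J. Langford, R. Schapire. Contextual bandit learning with predictable rewards. AISTATS, 2012.
3. A. Agarwal, D. Hsu, S. Kale, J. Langford, L. Li, R. Schapire. Taming the monster: a fast and simple algorithm for contextual bandits. ICML, 2014.
4. A. Agarwal, H. Luo, B. Neyshabur, R. Schapire. Corralling a band of bandit algorithms. COLT, 2017.
5. P. Auer, N. Cesa-Bianchi, Y. Freund, R. Schapire. The nonstochastic multiarmed bandit problem. SIAM J. Comput., 2002.
6. K. Banihashem, M. Hajiaghayi. Near-optimal regret for oracle-efficient adversarial contextual bandits. arXiv:2611.17109, 2026.
7. K. Banihashem, M. Hajiaghayi, S. Shin, M. Springer. An improved relaxation for oracle-efficient adversarial contextual bandits. NeurIPS, 2023.
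8. G. Buzaglo, E. Hazan. Oracle-efficient online classification with stochastic inputs and adversarial outputs. arXiv:2609.33760, 2026.
9. N. Cesa-Bianchi, Y. Mansour, G. Stoltz. Improved second-order bounds for prediction with expert advice. Machine Learning, 2007.
10. A. Daniely, A. Gonen, S. Shalev-Shwartz. Strongly adaptive online learning. ICML, 2015.
11. M. Dudík, D. Hsu, S. Kale, N. Karampatziakis, J. Langford, L. Reyzin, T. Zhang. Efficient optimal learning for contextual bandits. UAI, 2011.
12. E. Hazan, T. Koren. The computational power of optimization in online learning. STOC, 2016.
13. A. Kalai, S. Vempala. Efficient algorithms for online decision problems. J. Comput. Syst. Sci., 2005.
14. A. Lazaric, R. Munos. Learning with stochastic inputs and adversarial outputs. J. Comput. Syst. Sci., 2012.
15. M. C. Menicucci, M. Beraha, S. Favaro, R. Lazzarini. Bayesian nonparametric privacy-preserving synthetic data generation: I. Discrete data. arXiv:2606.26073, 2026.
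16. B. K. Natarajan. On learning sets and functions. Machine Learning, 1989.
17. A. Rakhlin, K. Sridharan. BISTRO: an efficient relaxation-based method for contextual bandits. ICML, 2016.
18. D. B. Rubin. The Bayesian bootstrap. Ann. Statist., 1981.
19. V. Syrgkanis, H. Luo, A. Krishnamurthy, R. Schapire. Improved regret bounds for oracle-based adversarial contextual bandits. NeurIPS, 2016.
20. S. Voitovych, A. Block, A. Rakhlin, A. Shetty. Oracle-efficient and parameter-free agnostic smoothed online learning. arXiv:2610.10499, 2026.
21. C. Wu, J. Sima, W. Szpankowski. Oracle-efficient hybrid online learning with unknown distribution. COLT, 2024.
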